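\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\free}{{\rm F}}
\newcommand{\per}{{\rm P}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Universal finite-size scaling at arbitrary coupling for the hierarchical\\
$|\varphi|^4$ and $O(n)$ models in dimensions 4 and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the critical behaviour and finite-size scaling of the hierarchical $n$-component $|\varphi|^4$ model for every coupling $g>0$, every block size $L\ge2$, every $n\ge1$ and every dimension $d\ge4$, with free and periodic boundary conditions. Michta, Park and Slade obtained the Gaussian and non-Gaussian limit laws of the average field for large $L$ and small $g$. We remove both restrictions, and prove the same laws for the hierarchical Ising, $XY$, Heisenberg and general $O(n)$ models. We also show that one universal profile describes the moments of the average field along every sequence of parameters which tends to the critical point, from either side. In particular, for $d=4$ the magnetisation vanishes as $\eps^{1/2}(\log\eps^{-1})^{3/(n+8)}$. The proof applies the maximum principle to an exact flow equation for the Legendre transform of the pressure. It needs no small parameter and no computer assistance.
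\end{abstract}

\section{Introduction and main results}

\subsection{Critical behaviour beyond weak coupling}

The $n$-component $|\varphi|^4$ model has Hamiltonian
\begin{equation}\label{eq:H}
H(\varphi)=\frac12(\varphi,(-\Delta)\varphi)+\sum_x\Big(\frac14g|\varphi_x|^4+\frac12\nu|\varphi_x|^2\Big),
\qquad \varphi_x\in\R^n .
\end{equation}
Universality predicts that its critical behaviour is the same for all $g>0$, and also for the $O(n)$ model, which is its limit of infinite coupling. On $\mathbb{Z}^d$ with $d\ge4$ and $n=1$, correlation inequalities show that scaling limits are Gaussian at any coupling \cite{Aize82,Froh82,AD21}. Exact logarithmic corrections for general $n$ have come from renormalisation group (RG) methods, which are designed for a small neighbourhood of the Gaussian fixed point. This is so even for hierarchical models \cite{Dyso69,BS73,BBS19}.

For the hierarchical model in dimensions $d\ge4$, Michta, Park and Slade \cite{MPS} found the critical windows for periodic and free boundary conditions (PBC and FBC), and the law of the average field inside and above these windows. Their analysis has been extended to the two-point function \cite{PS}, and in part to the Euclidean torus \cite{Park}. In all three papers the block size $L$ is large, and $g$ is small depending on $L$. It is conjectured in \cite[Section~1.4.1]{MPS} that the critical behaviour is unchanged for all $L\ge2$ and $g>0$.

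\medskip\noindent
For all $d\ge4$, $n\ge1$ and $L\ge2$, we prove that:
\begin{itemize}
\item The three limit theorems of \cite{MPS} hold for every $g>0$, and for the $O(n)$ model.
\item The universal profile is valid along every sequence $\nu_N\to\nu_c$. In \cite{MPS}, the distance from the window is restricted; on the ordered side it is at most $(\log N)^{1/4}$ window widths for $d=4$, and $N^{1/4}$ widths for $d>4$.
\item The magnetisation at $\nu_c-\eps$ is asymptotic to a multiple of $\eps^{1/2}(\log\eps^{-1})^{3/(n+8)}$ for $d=4$, and of $\eps^{1/2}$ for $d>4$.
\item The effective critical point for FBC has an explicit formula for $4\le d<8$. Previously this was known for $d=4,5$ at weak coupling.
\end{itemize}

\noindent{\bf Notation.} The relation $a\sim b$ means that $a/b\to1$, and $a\asymp b$ means that $a/b$ lies between positive constants. The positive constants $c,C$ may depend on $d,n,L,g$ and may vary between occurrences. We write $\xi$ for a standard Gaussian vector in $\R^n$.

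\subsection{The hierarchical models}

Let $d\ge4$ and $L>1$ be real numbers such that $L^d$ is an integer. This covers all integers $d\ge4$ and $L\ge2$, as well as Dyson's choice $L^d=2$. Let $\Lambda_N$ be a set of $L^{dN}$ sites with nested partitions into $j$-blocks of $L^{dj}$ sites, $0\le j\le N$. Let $Q_j$ be the operator which averages over $j$-blocks. The Laplacians of \cite[Section~2.1]{MPS} are
\begin{equation}\label{eq:Lap}
-\Delta_N^\per=\sum_{j=1}^NL^{-2(j-1)}(Q_{j-1}-Q_j),\qquad
-\Delta_N^\free=-\Delta_N^\per+qL^{-2N}Q_N,\qquad q=\frac{1-L^{-d}}{1-L^{-d-2}}<1 .
\end{equation}
For $*\in\{\per,\free\}$, let $\langle\cdot\rangle^*_{\nu,N}$ be expectation for the probability measure proportional to
\[
e^{-\frac12(\varphi,(-\Delta_N^*)\varphi)}\prod_{x\in\Lambda_N}P_\nu(d\varphi_x).
\]
We treat two choices of $P_\nu$ together.
\begin{itemize}
\item \emph{The $|\varphi|^4$ model:} $P_\nu(d\varphi)=e^{-\frac14g|\varphi|^4-\frac12\nu|\varphi|^2}d\varphi$, with any fixed $g>0$ and with $\nu\in\R$.
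\item \emph{The $O(n)$ model:} $P_\nu$ is uniform on the sphere $|\varphi|^2=1/\nu$. Here $\nu>0$ is the temperature.
\end{itemize}
The average field is $\Phi_N=L^{-dN}\sum_x\varphi_x$, and the susceptibility is $\chi_N^*=n^{-1}L^{dN}\langle|\Phi_N|^2\rangle^*_{\nu,N}$.

\subsection{Main results}

All results hold for both models, both boundary conditions, all $n\ge1$, and all $d,L$ as above. Let $\hat\gamma=\frac{n+2}{n+8}$ and $B=(n+8)(1-L^{-d})$. Given positive constants $A$ and $g_\infty$, we set
\begin{equation}\label{eq:GZbar}
\bar G(\sigma)=\begin{cases}(B\sigma)^{-1}\log L^2&(d=4)\\ g_\infty&(d>4),\end{cases}
\qquad
\bar Z(\sigma)=\begin{cases}A^{-1}\sigma^{-\hat\gamma}&(d=4)\\ A^{-1}&(d>4).\end{cases}
\end{equation}

\subsubsection{Critical behaviour in infinite volume}

\begin{theorem}[Massive Gaussian limit and magnetisation]\label{thm:infinite}
There are a critical value $\nu_c$ and constants $A,g_\infty>0$, independent of the boundary condition, with the following properties.
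\begin{enumerate}
\item For each $\eps>0$ there is an $m_\eps^2>0$, independent of the boundary condition, such that
\[
\lim_{N\to\infty}\big\langle e^{J\cdot L^{dN/2}\Phi_N}\big\rangle^*_{\nu_c+\eps,N}=e^{|J|^2/(2m_\eps^2)}\qquad(J\in\R^n).
\]
All moments converge, so $\chi_N^*\to m_\eps^{-2}$. As $\eps\downarrow0$, $m_\eps^2\sim\eps\bar Z(\log\eps^{-1})$.
\item Let $p\in\N$. The upper and lower limits as $N\to\infty$ of $(\langle|\Phi_N|^{2p}\rangle^*_{\nu_c-\eps,N})^{1/p}$ are both asymptotic, as $\eps\downarrow0$, to
\[
\eps\,\frac{\bar Z(\log\eps^{-1})}{\bar G(\log\eps^{-1})}
=\begin{cases}B(A\log L^2)^{-1}\,\eps\,(\log\eps^{-1})^{6/(n+8)}&(d=4)\\ (Ag_\infty)^{-1}\,\eps&(d>4).\end{cases}
\]
\end{enumerate}
\end{theorem}

\subsubsection{The universal profile throughout the critical region}

The profile, the window scale and the FBC shift scale are those of \cite{MPS}:
\[
\Sigma_{n,k}(s)=\frac{\int_{\R^n}|x|^ke^{-\frac14|x|^4-\frac12s|x|^2}dx}{\int_{\R^n}e^{-\frac14|x|^4-\frac12s|x|^2}dx},\qquad
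w_N=\frac{\bar G(\log L^{2N})^{1/2}}{L^{dN/2}\bar Z(\log L^{2N})},\qquad
v_N=\frac{L^{-2N}}{\bar Z(\log L^{2N})}.
\]

\begin{theorem}[Universal profile]\label{thm:profile}
There are effective critical points $\nu^\per_{c,N}=\nu_c$ and
\begin{equation}\label{eq:nuF}
\nu^\free_{c,N}=\nu_c-qv_N\times
\begin{cases}1+O(N^{-1}\log N)&(d=4)\\ 1+O(NL^{-2N}+NL^{-(d-4)N})&(d>4)\end{cases}
\end{equation}
for which the following holds. Let $\eps_N$ be any real sequence with $\eps_N\to0$, and put
\[
\ell_N=\min\{\log L^{2N},\log|\eps_N|^{-1}\},\qquad
h_N=\big(L^{dN}\bar G(\ell_N)\big)^{-1/4},\qquad
s_N=\eps_N\bar Z(\ell_N)L^{dN}h_N^2 .
\]
Then, for every $p\in\N$,
\begin{equation}\label{eq:main}
\big\langle|\Phi_N|^{2p}\big\rangle^*_{\nu^*_{c,N}+\eps_N,N}\sim h_N^{2p}\,\Sigma_{n,2p}(s_N)\qquad(N\to\infty).
\end{equation}
\end{theorem}

\subsubsection{Limit laws inside and above the critical window}

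\begin{corollary}\label{cor:laws}
Let $J\in\R^n$ and $\nu_N=\nu^*_{c,N}+\eps_N$.
\begin{enumerate}
\item If $\eps_N/w_N\to s\in\R$, then $h_N\sim(BN)^{1/4}L^{-N}$ for $d=4$, $h_N=g_\infty^{-1/4}L^{-dN/4}$ for $d>4$, and
\[
\lim_{N\to\infty}\big\langle e^{J\cdot\Phi_N/h_N}\big\rangle^*_{\nu_N,N}
=\frac{\int_{\R^n}e^{J\cdot x}e^{-\frac14|x|^4-\frac12s|x|^2}dx}{\int_{\R^n}e^{-\frac14|x|^4-\frac12s|x|^2}dx}.
\]
\item If $\eps_N/v_N\to s>0$, then $\langle e^{J\cdot L^{(d-2)N/2}\Phi_N}\rangle^*_{\nu_N,N}\to e^{|J|^2/(2s)}$.
\end{enumerate}
For $4\le d<8$, both statements remain true when $\nu^\free_{c,N}$ is replaced by $\nu_c-qv_N$.
\end{corollary}

\subsection{Discussion of main results}

\subsubsection{Comparison with earlier results}

Theorem~\ref{thm:infinite}(i), Theorem~\ref{thm:profile} and Corollary~\ref{cor:laws} contain the limit laws and moment asymptotics of \cite[Theorems~1.1--1.3]{MPS}. We do not revisit two supplementary statements of \cite[Theorem~1.1]{MPS}: the differentiability of $m_\eps^2$, and the behaviour of the constants as $g\downarrow0$.

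The closest results at strong coupling concern $d=4$ and $L^d=2$. Hara, Hattori and Watanabe \cite{HHW} gave a computer-assisted proof that the critical RG trajectory of the Ising model converges to the Gaussian fixed point. Watanabe \cite{Wata04} proved this for the $O(n)$ model with sufficiently large $n$. Theorem~\ref{thm:flow} below gives the convergence for every $n$ and $L$. Critical limit theorems for hierarchical vector models have also been derived from the Lee--Yang property \cite{Kozi97}. For one-component models started near the Gaussian fixed point, the asymptotics of the magnetisation, including the marginal case, are due to Bleher and Sinai and to Bleher; see the survey \cite{Bleh10}.

\subsubsection{Origins of the method}

Interpolation of a hierarchical RG step by a differential equation is used in \cite{HHW,Wata04}, and for percolation in \cite{Hutc}. Our equation \eqref{eq:chi} is Polchinski's equation \cite{Polc84} in the local potential approximation \cite{Feld87}, with a piecewise constant coefficient which makes it exact for fixed $L$. Its stochastic representation is standard \cite{BBD}. In the limit $L\downarrow1$, the Legendre transform is known to convert that equation into Litim's flow equation \cite{Morr05,Liti07}, and \eqref{eq:b} is the analogue for fixed $L$. We locate $\nu_c$ by a variant of the Bleher--Sinai argument \cite{BS73}, and we treat the last scale by the Gaussian convolution used for the Curie--Weiss model \cite{EN78}.

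The main new ingredient is Proposition~\ref{prop:barrier}. It bounds the running coupling constant by a supersolution which is infinite at a finite value of the field, in the manner of Keller and Osserman \cite{Kell57,Osse57}. This makes the size of the initial coupling immaterial.

\subsection{Open problems}

\noindent{\bf Problem 1.} Prove the plateau theorem of \cite{PS} for the two-point function at all couplings.

\smallskip\noindent{\bf Problem 2.} For each fixed $\nu<\nu_c$, show that the upper and lower limits in Theorem~\ref{thm:infinite}(ii) agree, and find the fluctuations of $|\Phi_N|$.

\subsection{Structure of proof and guide to the paper}

Section~\ref{sec:flow} derives the flow equations and their monotonicity properties. Section~\ref{sec:eff} states our two results about the flow, Theorem~\ref{thm:flow} and Proposition~\ref{prop:ordered}. Section~\ref{sec:main} deduces the main results from them. Section~\ref{sec:barriers} contains the maximum principle arguments and proves Proposition~\ref{prop:ordered}. Section~\ref{sec:RG} proves Theorem~\ref{thm:flow}. We use no estimates from \cite{BBS19,MPS}.

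\section{The flow equations}\label{sec:flow}

\subsection{Continuous integration over scales}

Let $\langle\cdot\rangle_{j,t}$ be the expectation on $\Lambda_j$ defined with the operator $-\Delta_j^\per+tQ_j$. With
\[
t_*=0\quad\text{(PBC)},\qquad t_*=qL^{-2N}\quad\text{(FBC)},\qquad t_N=L^{-2(N-1)},
\]
we have $\langle\cdot\rangle^*_{\nu,N}=\langle\cdot\rangle_{N,t_*}$ and $t_*\le L^{-2}t_N$. Define the pressure
\[
W_{j,t}(h)=L^{-dj}\log\big\langle e^{L^{dj}h\cdot\Phi_j}\big\rangle_{j,t}\qquad(h\in\R^n).
\]
By \eqref{eq:Lap}, the coefficient of $Q_j$ vanishes when $t=L^{-2(j-1)}$. The $(j-1)$-blocks are then independent, so $W_{j,t}=W_{j-1,t}$ at this value of $t$.

For $0<t\le1$, let $j(t)$ be the least $j\ge0$ with $L^{-2j}\le t$. Set $W_t=W_{j(t),t}$ and $\Omega=L^{dj(t)}$. Then $W_t$ is continuous and piecewise smooth in $t$, and $W_1$ is the pressure of one spin. The \emph{stopped flow} is defined in the same way with $\min\{j(t),N\}$ in place of $j(t)$. It agrees with $W_t$ for $t\ge L^{-2N}$, it extends continuously to $t=0$, and at $t=t_*$ it is the pressure of our model.

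The function $W_t$ is real analytic and $O(n)$ invariant, with positive definite Hessian. Hence
\[
\nabla W_t(h)=\chi_t(\zeta)h,\qquad \zeta=|h|^2,
\]
with $\chi_t$ smooth on $[0,\infty)$, $\chi_t>0$ and $\chi_t+2\zeta\chi_t'>0$. For the stopped flow, $\chi_{t_*}(0)=\chi_N^*$.

In the measure tilted by $h$, the mean of $|\Phi_j|^2$ is $|\nabla W_t|^2+\Omega^{-1}\Delta_hW_t$. Since $(\varphi,Q_j\varphi)=\Omega|\Phi_j|^2$, this mean equals $-2\partial_tW_t$ up to a term independent of $h$. Differentiation in $\zeta$ gives
\begin{equation}\label{eq:chi}
-\partial_t\chi=\big(\zeta\chi^2+\Omega^{-1}(n\chi+2\zeta\chi')\big)' .
\end{equation}

We rescale by setting
\[
t=e^{-\sigma},\qquad X(\zeta,\sigma)=t\chi_t(t^3\zeta),\qquad\rho(\sigma)=(\Omega t^2)^{-1}.
\]
The variables $t$ and $\sigma$ are always related in this way. A prime denotes a derivative in the field variable, and a dot denotes $\partial_\sigma$, taken from the left at the jumps of $\Omega$. Equation \eqref{eq:chi} becomes
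\begin{equation}\label{eq:X}
\dot X=\cL_{n+2}X+X^2-X,\qquad \cL_m=\rho\,(2\zeta\partial_\zeta^2+m\partial_\zeta)+(2X-3)\zeta\partial_\zeta .
\end{equation}
For the unstopped flow, which is the one meant unless we say otherwise,
\begin{equation}\label{eq:rho}
L^{-d}e^{-(d-4)\sigma/2}\le\rho(\sigma)\le e^{-(d-4)\sigma/2}\le1 .
\end{equation}

\begin{lemma}\label{lem:reg}
For each $j$, and locally uniformly in $(t,\nu)$, the functions $\zeta\chi'$ and $\partial_\zeta^k\chi$ $(k\ge0)$ are bounded on $[0,\infty)$. All mixed derivatives of $\chi$ in $\zeta$ and $\nu$ grow at most polynomially in $\zeta$.
\end{lemma}

\begin{proof}
The centred moments of $\varphi$ in the tilted measure are bounded uniformly in $h$. This is clear for the $O(n)$ model. For the $|\varphi|^4$ model, $\frac14g|\varphi_x|^4-\frac12C|\varphi_x|^2$ differs by a bounded function from the convex function $\frac14g(|\varphi_x|^2-C/g)_+^2$. The tilted measure is therefore comparable, uniformly in $h$, to a measure whose Hamiltonian has Hessian at least $1$. In such a measure, the centred absolute moments of each coordinate are at most those of a standard Gaussian \cite[Theorem~5.1]{BL76}.

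The derivatives of $W$ are cumulants. Thus its $h$-derivatives of order at least two are bounded, the mean of $\varphi$ is $O(|h|)$, and mixed derivatives in $h,\nu$ grow polynomially. In particular, $\chi+2\zeta\chi'$ is bounded. To pass to $\zeta$-derivatives, note that if $F(h)=\tilde F(h^2)$ on $\R$, then $\tilde F'(h^2)=\frac12\int_0^1F''(sh)ds$, and iterate.
\end{proof}

\subsection{Derivatives and monotonicity}

We define
\[
f=-e^{-\sigma}\partial_\nu X,\qquad\tilde f=e^{-\sigma}\partial_\nu f,\qquad H=2X+2\zeta X'.
\]
We write $X_k,f_k,\tilde f_k$ for the $k$th derivatives in $\zeta$, and $x_k(\sigma)=X_k(0,\sigma)$. Differentiation of \eqref{eq:X} gives equations of the form
\begin{equation}\label{eq:linear}
\dot F=\cL_mF+UF+S,
\end{equation}
with the following coefficients:
\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
F&m&U&S\\ \hline
X_1&n+4&H+2X-4&0\\
X_2&n+6&3H-7&6X_1^2\\
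X_3&n+8&4H-10&24X_1X_2+6\zeta X_2^2\\
f&n+2&H-2&0\\
f_1&n+4&2H-5&H'f\\
f_2&n+6&3H-8&3H'f_1+H''f\\
\tilde f&n+2&H-3&-2(\zeta f^2)'\\
\tilde f_1&n+4&2H-6&H'\tilde f-2(\zeta f^2)''
\end{array}
\end{equation}

The operator $\cL_m$ is the action of $\frac12\rho\Delta+(X-\frac32)x\cdot\nabla$ on functions of $\zeta=|x|^2$, $x\in\R^m$. By Lemma~\ref{lem:reg}, on bounded time intervals the drift is globally Lipschitz, $U$ is bounded, and $F,S$ grow polynomially. Let $\zeta_s$ be the squared norm of the associated diffusion, started from $\zeta_\sigma=\zeta$ and run with $s$ decreasing. For $0\le\sigma_0\le\sigma$, the Feynman--Kac formula gives
\begin{equation}\label{eq:FK}
F(\zeta,\sigma)=\E\Big[e^{\int_{\sigma_0}^\sigma U}F(\zeta_{\sigma_0},\sigma_0)+\int_{\sigma_0}^\sigma e^{\int_s^\sigma U}S(\zeta_s,s)\,ds\Big],
\end{equation}
where $U$ is integrated along the path.

\begin{lemma}\label{lem:sign}
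For the flow and the stopped flow, $X_1<0$ and $f>0$ everywhere.
\end{lemma}

\begin{proof}
In both cases $S=0$, so by \eqref{eq:FK} it suffices to consider $\sigma=0$, that is, a single spin. Let $\psi(s)$ be the average of $e^{s\omega_1}$ over unit vectors $\omega\in\R^n$. The product formula for Bessel functions gives $\psi(s)=\prod_k(1+s^2/j_k^2)$, where $j_k$ are the positive zeros of $J_{n/2-1}$. For the $O(n)$ model this yields $\chi_1(\zeta)=\sum_k2/(\nu j_k^2+\zeta)$, and both signs follow.

For the $|\varphi|^4$ model, let $R=|\varphi|$ and let the field be $h>0$ in the first direction. Write $\psi'(s)=sp(s^2)$, where $p$ is a power series with positive coefficients. Integration by parts gives $h=\E_h[(1+\nu+gR^2)\varphi^{(1)}]$, so
\begin{equation}\label{eq:single}
1/\chi_1(\zeta)=1+\nu+g\,\hat\E_\zeta R^2 .
\end{equation}
Here $\hat\E_\zeta$ is the law of $R$ at $h=0$, reweighted by $R^2p(\zeta R^2)$. The $\zeta$-derivative of $\hat\E_\zeta R^2$ is the covariance of $R^2$ and $R^2p'(\zeta R^2)/p(\zeta R^2)$. Both are strictly increasing in $R$ for each $\zeta\ge0$, so $\chi_1'<0$.

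Next, $\chi_1$ is the $\E_h$-mean of $R\psi'(hR)/(h\psi(hR))$, interpreted as $R^2/n$ at $h=0$. This is strictly increasing in $R$ because $\psi$ is log-convex. Its covariance with $R^2$ is therefore positive, and it equals $-2\partial_\nu\chi_1$.
\end{proof}

We define the renormalised mass $u$, its rescaled version $\mu$, the running coupling constant $G$, and the mass derivative $Z$ by
\begin{equation}\label{eq:couplings}
u=\frac1{\chi_t(0)}-t,\qquad\mu=\frac ut=\frac1{x_0}-1,\qquad G=-\frac{x_1}{x_0^4}>0,\qquad Z=\partial_\nu u=\frac{f(0)}{x_0^2}>0 .
\end{equation}
Evaluation of \eqref{eq:X} and \eqref{eq:linear} at $\zeta=0$ gives
\begin{gather}
\dot\mu=\mu+(n+2)\rho G(1+\mu)^{-2},\qquad\dot u=(n+2)t\rho G(1+\mu)^{-2}>0,\label{eq:mu}\\
\dot G=\rho\Big(4(n+2)\frac{x_1^2}{x_0^5}-(n+4)\frac{x_2}{x_0^4}\Big),\qquad
\dot Z=(n+2)\rho\Big(\frac{f_1(0)}{x_0^2}-\frac{2x_1f(0)}{x_0^3}\Big).\label{eq:GZ}
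\end{gather}
Thus $u$ increases as $t$ decreases. On the other hand, $t+u$ decreases as $t$ decreases, because $-\partial_t\chi_t(0)$ is a positive multiple of the variance of $|\Phi_j|^2$. These facts also hold for the stopped flow.

Lemma~\ref{lem:sign} has two further consequences. Since $\chi_t$ is decreasing in $\zeta$,
\begin{equation}\label{eq:subG}
\langle e^{J\cdot\Phi_N}\rangle^*_{\nu,N}\le\exp\big(\tfrac1{2n}|J|^2\langle|\Phi_N|^2\rangle^*_{\nu,N}\big).
\end{equation}
Since $U\le4x_0-4$ for $F=X_1$, \eqref{eq:FK} gives, for either flow and for $t\le\hat t$,
\begin{equation}\label{eq:supbound}
\sup|\chi_t'|\le\sup|\chi_{\hat t}'|\,\exp\Big(4\int_t^{\hat t}\chi_s(0)\,ds\Big).
\end{equation}

\subsection{The Legendre transform}

We now use the squared magnetisation as the independent variable. Let
\[
z=\zeta X^2,\qquad b(z,\sigma)=1/X,\qquad a=1/(X+2\zeta X_1),\qquad w=\partial_zb .
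\]
Then $dz/d\zeta=1/(ab)>0$. The range of $z$ is $[0,\infty)$ for the $|\varphi|^4$ model and $[0,e^\sigma/\nu)$ for the $O(n)$ model. By the chain rule and $\zeta=zb^2$,
\begin{equation}\label{eq:dict}
w=-ab^3X_1>0,\qquad a=b+2zw,\qquad b(0,\sigma)=1+\mu,\qquad w(0,\sigma)=G .
\end{equation}
Differentiation of $X(zb^2,\sigma)=1/b$ at fixed $z$ gives $\dot b=-ab\dot X$. Equation \eqref{eq:X} can be written as
\[
\dot X=\partial_\zeta\big[z+\rho\big(a^{-1}+(n-1)b^{-1}\big)\big]-X-3\zeta X_1 .
\]
Since $ab\,\partial_\zeta=\partial_z$ and $ab(X+3\zeta X_1)=b-zw$, we obtain
\begin{align}
\dot b&=b-1-zw+\rho\Big[\frac{3w+2zw'}{a^2}+(n-1)\frac w{b^2}\Big],\label{eq:b}\\
\dot w&=-zw'+\rho\Big[\frac{5w'+2zw''}{a^2}-\frac{2(3w+2zw')^2}{a^3}+(n-1)\Big(\frac{w'}{b^2}-\frac{2w^2}{b^3}\Big)\Big].\label{eq:w}
\end{align}

For the ordered phase we use the unscaled function $\beta(y,t)=t\,b(y/t,\sigma)$. It is $1/\chi_t$ as a function of $y=|\nabla W_t|^2$, and the range of $y$ does not depend on $t$. It obeys $\beta'=w>0$ and
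\begin{equation}\label{eq:beta}
-\partial_t\beta=-1+\frac1\Omega\Big[\frac{3\beta'+2y\beta''}{(\beta+2y\beta')^2}+(n-1)\frac{\beta'}{\beta^2}\Big],\qquad\frac1\Omega\le t^{d/2}.
\end{equation}

\section{The effective coupling and the renormalised mass}\label{sec:eff}

\subsection{The flow near the critical point}

We define three functions of $\sigma$ by
\[
\begin{array}{llll}
\lambda=1+\sigma,&\alpha=(1+\sigma)^{-1},&\omega=\sigma^{-1}\log\sigma&(d=4),\\[2pt]
\lambda=1,&\alpha=e^{-(d-4)\sigma/2},&\omega=\sigma(e^{-\sigma}+\alpha)&(d>4).
\end{array}
\]
In all dimensions $\alpha=t^{d/2-2}/\lambda\asymp\rho/\lambda$, and $\alpha$ decreases to zero.

\begin{theorem}\label{thm:flow}
There are $\nu_c$, a compact interval $I$ with $\nu_c$ in its interior, and constants $A,g_\infty>0$ and $K>2/(1-L^{-2})$ such that the set
\[
\A=\{(\sigma,\nu)\in[0,\infty)\times I:K^{-1}\le1+\mu(\sigma,\nu)\le3\}
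\]
has the following properties.
\begin{enumerate}
\item For all $\sigma$, $(\sigma,\nu_c)\in\A$ and $\mu(\sigma,\nu_c)=O(\alpha)$. Moreover, $\nu>\nu_c$ if and only if $u(\sigma,\nu)>0$ for some $\sigma$.
\item If $(\sigma,\nu)\in\A$, then $(s,\nu)\in\A$ for all $0\le s\le\sigma$. On $\A$, $\sup_\zeta|X_1|\le C\lambda^{-1}$ and $\sup_\zeta|X_2|\le C\lambda^{-2}$.
\item Uniformly on $\A$, as $\sigma\to\infty$, $G=\bar G(\sigma)(1+O(\omega))$ and $Z=\bar Z(\sigma)(1+O(\omega))$.
\end{enumerate}
\end{theorem}

In particular, $X\to1$ locally uniformly at $\nu_c$. This is the convergence of the critical trajectory to the Gaussian fixed point.

For $\nu<\nu_c$ we must follow the flow after it leaves $\A$. The next proposition shows that by then the magnetisation is essentially fixed.

\begin{proposition}\label{prop:ordered}
Given $\delta\in(0,\frac12]$ and $\eta\in(0,\frac14]$, there is a $C_0$ such that the following holds for all $N$. Let $t_N\le\hat t\le1$ and $y_0\ge C_0\hat t^{\,d/2-1}$. Suppose that $\beta(\cdot,\hat t)$ is defined on $[0,3y_0]$, and that on this interval
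\begin{equation}\label{eq:orderedhyp}
\Big|\frac{\beta(y,\hat t)}{\hat t-t_*}-1-\delta\Big(\frac y{y_0}-1\Big)\Big|<\eta\delta .
\end{equation}
Then
\[
\frac{\beta((1-3\eta)y_0,t_N)}{t_N-t_*}\le1-\tfrac12\eta\delta,\qquad
\frac{\beta((1+3\eta)y_0,t_N)}{t_N-t_*}\ge1+\eta\delta .
\]
\end{proposition}

\subsection{Effective critical points}

Since $Z>0$, the section $\{\nu:(\sigma,\nu)\in\A\}$ is an interval. It contains $\nu_c$, and on it Theorem~\ref{thm:flow} gives
\begin{equation}\label{eq:ulinear}
u(\sigma,\nu)=(\nu-\nu_c)\bar Z(\sigma)(1+O(\omega))+O(t\alpha).
\end{equation}
As $|u|\le2t$ on $\A$, the section lies in the interior of $I$ for large $\sigma$. Then $1+\mu$ takes every value in $[K^{-1},3]$ on it.

Let $\sigma_N=-\log t_N$. For large $N$ we define $\nu^\free_{c,N}$ as the unique solution of
\[
u(\sigma_N,\nu^\free_{c,N})=-qL^{-2N}.
\]
This says that $1+\mu=1-qL^{-2}$, so the solution exists and $(\sigma_N,\nu^\free_{c,N})\in\A$. Formula \eqref{eq:nuF} follows from \eqref{eq:ulinear}. For both boundary conditions,
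\begin{equation}\label{eq:centre}
u(\sigma,\nu^*_{c,N})+t_*=O(t\alpha)\qquad(\sigma\le\sigma_N).
\end{equation}
For PBC this is Theorem~\ref{thm:flow}(i). For FBC it follows by integrating $\dot u=O(t\alpha)$ from $\sigma$ to $\sigma_N$.

\section{Proof of main results}\label{sec:main}

In this section we assume Theorem~\ref{thm:flow} and Proposition~\ref{prop:ordered}.

\subsection{Integration at the final scale}

\begin{lemma}\label{lem:gauss}
Let $t_N\le\hat t=e^{-\hat\sigma}\le1$, $r=u(\hat\sigma)+t_*$ and $k=\sup|X_1(\cdot,\hat\sigma)|$. Suppose that $c\le r/\hat t\le c^{-1}$. Then, with constants depending on $c$,
\[
\frac1{\chi_N^*}=r\big(1+O(k\hat t^{\,d/2-2})\big),\qquad
\log\big\langle e^{J\cdot\Phi_N(L^{dN}/\chi_N^*)^{1/2}}\big\rangle^*_{\nu,N}=\frac{|J|^2}2+O\Big(\frac{k|J|^4}{L^{dN}\hat t^{\,2}}\Big).
\]
\end{lemma}

\begin{proof}
Consider the stopped flow for $t_*\le t\le\hat t$. The monotonicity of $u$ and of $t+u$ gives $r\le1/\chi_t(0)\le r+\hat t$. By \eqref{eq:supbound}, $\sup|\chi_t'|\le Ck\hat t^{\,-4}$. Since $\Omega\ge\hat t^{\,-d/2}$,
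\[
0\le-\partial_tu=\frac{(n+2)|\chi_t'(0)|}{\Omega\chi_t(0)^2}\le Ck\hat t^{\,d/2-2}.
\]
Integration gives the first claim. The second follows by inserting $h=J(L^{dN}\chi_N^*)^{-1/2}$ in $W_{t_*}(h)=\frac12\chi_N^*|h|^2+O(k\hat t^{\,-4}|h|^4)$.
\end{proof}

When the mass is small or negative, we add an independent Gaussian vector to $\Phi_N$. Let
\[
\tau_N=t_N-t_*,\qquad\Psi_N=\Phi_N+(L^{dN}\tau_N)^{-1/2}\xi .
\]
The measure $\langle\cdot\rangle_{N,t_*}$ is $\langle\cdot\rangle_{N,t_N}$ reweighted by $\exp(\frac12L^{dN}\tau_N|\Phi_N|^2)$. Under it, the density of $\Psi_N$ is thus proportional to $\exp(-L^{dN}[\frac12\tau_N|x|^2-W_{t_N}(\tau_Nx)])$. For any $\mathfrak h>0$, the density of $\Psi_N/\mathfrak h$ is proportional to
\begin{equation}\label{eq:HS}
\exp\Big(-\int_0^{|x|}s\,\pi_N(s)\,ds\Big),\qquad
\pi_N(s)=L^{dN}\mathfrak h^2\tau_N\big(1-\tau_N\chi_{t_N}(\tau_N^2\mathfrak h^2s^2)\big).
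\end{equation}
By Lemma~\ref{lem:sign}, $\pi_N$ is increasing. This is all the large-field control that we need.

\begin{lemma}\label{lem:radial}
Let $Y_N\in\R^n$ have density proportional to $\exp(-\int_0^{|x|}s\pi_N(s)ds)$, where $\pi_N$ is any continuous increasing function. Let $p\in\N$.
\begin{enumerate}
\item If $\pi_N\to\pi$ locally uniformly and $\pi$ is positive somewhere, then $\E|Y_N|^{2p}$ converges to the corresponding moment for $\pi$.
\item If $\pi_N(s_-)\to-\infty$ and $\pi_N(s_+)\to+\infty$, where $0<s_-<s_+$, then all limit points of $\E|Y_N|^{2p}$ lie in $[s_-^{2p},s_+^{2p}]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), monotonicity gives a uniform Gaussian bound, and dominated convergence applies. In (ii), the density of $|Y_N|$ has logarithmic derivative $(n-1)/s-s\pi_N(s)$. This is at least $s|\pi_N(s_-)|$ on $(0,s_-]$ for large $N$, and it tends to $-\infty$ uniformly on $[s_+,\infty)$. Hence $(s_--|Y_N|)_+$ and $(|Y_N|-s_+)_+$ tend to zero in $L^{2p}$.
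\end{proof}

After rescaling, the lemma also gives
\begin{equation}\label{eq:Sigma}
\Sigma_{n,2p}(s)\sim s^{-p}\E|\xi|^{2p}\quad(s\to+\infty),\qquad\Sigma_{n,2p}(s)\sim|s|^p\quad(s\to-\infty).
\end{equation}

\subsection{Proof of Theorem~\ref{thm:profile}}

We have already proved \eqref{eq:nuF}. Let $\nu_N=\nu^*_{c,N}+\eps_N$, so that $\nu_N\to\nu_c$, and let $r_N=\eps_N\bar Z(\ell_N)$. For $\sigma\le\sigma_N$ define
\[
r(\sigma)=u(\sigma,\nu_N)+t_*,\qquad\theta(\sigma)=\frac{r(\sigma)}{t-t_*}.
\]
Then $1+\mu=(1-t_*/t)(1+\theta)$ and $0\le t_*/t\le L^{-2}$. It suffices to show that every subsequence has a further subsequence along which \eqref{eq:main} holds. We may therefore assume that $\eps_N$ has constant sign, that $s_N$ converges in $[-\infty,\infty]$, and that either $\theta(\sigma_N)\to0$ or $|\theta(\sigma_N)|\ge\delta_0$ for some $\delta_0\in(0,\frac12]$.

We choose a scale $\hat\sigma=\hat\sigma_N$. If $\theta(\sigma_N)\to0$, let $\hat\sigma=\sigma_N$. Otherwise, fix $\delta\in(0,\delta_0]$ and a time after which $|\mu(\sigma,\nu_c)|\le\delta/2$. Let $\hat\sigma$ be the first later time with $|\theta|=\delta$. Since $\theta(\sigma)\to\mu(\sigma,\nu_c)$ locally uniformly, $\hat\sigma$ exists for large $N$, is at most $\sigma_N$, and tends to infinity.

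In both cases $(\hat\sigma,\nu_N)\in\A$. Write $\hat t=e^{-\hat\sigma}$. In the rest of the proof, $r,\theta,G,\lambda,\alpha$ are evaluated at $\hat\sigma$. By \eqref{eq:centre} and Theorem~\ref{thm:flow}(iii),
\[
r=\eps_N\bar Z(\hat\sigma)(1+o(1))+O(\hat t\alpha).
\]
Hence $|\eps_N|\bar Z(\hat\sigma)\le C\hat t$, with a matching lower bound when $|\theta|=\delta$. In either case $\ell_N\sim\hat\sigma$, and so
\begin{equation}\label{eq:rG}
r=r_N(1+o(1))+O(\hat t\alpha),\qquad G\sim\bar G(\ell_N)\asymp\lambda^{-1}.
\end{equation}
When $|\theta|=\delta$, it follows that $r\sim r_N$ and $|s_N|=|r_N|(L^{dN}/\bar G(\ell_N))^{1/2}\ge c\delta\alpha^{-1/2}\to\infty$.

\medskip\noindent\emph{Case $\theta(\sigma_N)\to0$.}
Here $L^{dN}h_N^2\tau_N\asymp\alpha^{-1/2}$ and $h_N^2/(\lambda t_N)\asymp\alpha^{1/2}$. By Theorem~\ref{thm:flow},
\[
X(\zeta)=x_0+x_1\zeta\,(1+O(\zeta/\lambda)).
\]
Also, $\tau_N\chi_{t_N}(0)=(1+\theta)^{-1}$ and $\chi_{t_N}'(0)=-G\chi_{t_N}(0)^4$. With $\mathfrak h=h_N$, \eqref{eq:HS} becomes
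\[
\pi_N(s)=\tilde s_N+\frac{L^{dN}h_N^4G}{(1+\theta)^4}\,s^2\big(1+O(\alpha^{1/2}s^2)\big),\qquad
\tilde s_N=\frac{L^{dN}h_N^2r}{1+\theta}.
\]
The coefficient of $s^2$ tends to $1$. By \eqref{eq:rG}, $\tilde s_N=s_N(1+o(1))+O(\alpha^{1/2})$. Since $\theta\to0$, we also have $\alpha^{1/2}s_N\to0$.

If $s_N$ has a finite limit, apply Lemma~\ref{lem:radial}(i) to $\Psi_N/h_N$. If $s_N\to+\infty$, apply it to $s_N^{1/2}\Psi_N/h_N$, for which the limit is $\pi=1$. If $s_N\to-\infty$, apply Lemma~\ref{lem:radial}(ii) to $|s_N|^{-1/2}\Psi_N/h_N$. For this variable $\pi_N(s)=s_N^2(s^2-1+o(1))$, so $s_\pm$ can be taken arbitrarily close to $1$.

With \eqref{eq:Sigma}, this proves \eqref{eq:main} for $\Psi_N$. The Gaussian vector $(\Psi_N-\Phi_N)/h_N$ has variance $O(\alpha^{1/2})=o((1+|s_N|)^{-1})$. Minkowski's inequality then gives \eqref{eq:main} for $\Phi_N$.

\medskip\noindent\emph{Case $\theta=\delta$.}
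Apply Lemma~\ref{lem:gauss} with $k\le C/\lambda$. Both error terms are $O(\alpha)$. Thus
\[
\langle|\Phi_N|^{2p}\rangle^*_{\nu_N,N}\sim(L^{dN}r_N)^{-p}\E|\xi|^{2p}=h_N^{2p}s_N^{-p}\E|\xi|^{2p},
\]
which is \eqref{eq:main} by \eqref{eq:Sigma}.

\medskip\noindent\emph{Case $\theta=-\delta$.}
The sign of $\theta$ is that of $\eps_N$, so we remain in this case if we decrease $\delta$. Let $y_0=|r|/G$. Then $y_0\sim|s_N|h_N^2$ and $y_0\asymp\delta\lambda\hat t$, with constants independent of $\delta$.

For small $\delta$ and $\zeta\le C\delta\lambda$, Theorem~\ref{thm:flow} gives $X=x_0+O(\delta)$, $\zeta X_1=O(\delta)$ and $X_1=x_1(1+O(\delta))$. For a suitable $C$, these values of $\zeta$ cover $0\le y\le3y_0$. By \eqref{eq:dict}, $\beta'=G(1+O(\delta))$ on that interval. Moreover, $\beta(0,\hat t)=(1-\delta)(\hat t-t_*)$ and $Gy_0=\delta(\hat t-t_*)$. Given $\eta\in(0,\frac14]$, we can therefore fix $\delta$ so small that \eqref{eq:orderedhyp} holds. Since $y_0/\hat t^{\,d/2-1}\asymp\delta/\alpha\to\infty$, Proposition~\ref{prop:ordered} applies for large $N$.

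Take $\mathfrak h^2=y_0$ in \eqref{eq:HS}. The prefactor $L^{dN}y_0\tau_N$ is at least $cy_0/\hat t^{\,d/2-1}$, so it diverges. Let $s_\pm=(1\pm\eta)(1\pm3\eta)^{1/2}$. If $y$ is the squared magnetisation at the field $\tau_N\mathfrak hs$, then
\[
\tau_N\chi_{t_N}(\tau_N^2\mathfrak h^2s^2)=\frac{\tau_N}{\beta(y,t_N)}=\frac{(y/y_0)^{1/2}}s .
\]
At $s=s_+$, the second expression is at most $(1+\eta\delta)^{-1}$ if $y\ge(1+3\eta)y_0$, and otherwise the third is at most $(1+\eta)^{-1}$. At $s=s_-$, the second is at least $(1-\frac12\eta\delta)^{-1}$ if $y\le(1-3\eta)y_0$, and otherwise the third is at least $(1-\eta)^{-1}$. Hence $\pi_N(s_\pm)\to\pm\infty$.

The variance of $(\Psi_N-\Phi_N)/\mathfrak h$ tends to zero. By Lemma~\ref{lem:radial}(ii) and \eqref{eq:Sigma}, all limit points of the ratio of the two sides of \eqref{eq:main} lie in $[s_-^{2p},s_+^{2p}]$. We let $\eta\downarrow0$ to finish the proof. \qed

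\subsection{Proof of Theorem~\ref{thm:infinite} and Corollary~\ref{cor:laws}}

\begin{proof}[Proof of Theorem~\ref{thm:infinite}]
Let $\nu=\nu_c+\eps$. By Theorem~\ref{thm:flow}(i), $u(\hat\sigma)>0$ for some $\hat\sigma$. As $t\downarrow0$, $u$ increases and $t+u$ decreases, so $u$ has a limit $m_\eps^2\in(0,\infty)$. The same monotonicity for the stopped flow gives
\[
u(\sigma_N)\le1/\chi_N^*\le u(\sigma_N)+t_N,
\]
so $\chi_N^*\to m_\eps^{-2}$. Lemma~\ref{lem:gauss}, with $\hat\sigma$ fixed, gives convergence of the moment generating function, and hence of the moments.

Suppose that one of the asymptotic formulas as $\eps\downarrow0$ fails. Then there are $\eps^{(k)}\downarrow0$, and $N_k$ increasing as rapidly as we please, such that the ratio of the finite-volume moment at $\nu_c\pm\eps^{(k)}$ to its claimed asymptotic value stays away from $1$. Choose $N_k$ so that $L^{-2N_k}$ and $\nu_c-\nu^*_{c,N_k}$ are $o(\eps^{(k)})$. Then $\ell_{N_k}\sim\log(1/\eps^{(k)})$ and $s_{N_k}\to\pm\infty$. This contradicts \eqref{eq:main} and \eqref{eq:Sigma}.
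\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:laws}]
In both cases $\ell_N\sim\log L^{2N}$. In (i), $s_N\to s$. In (ii), $s_N\to\infty$ and $h_N^2/s_N\sim L^{-(d-2)N}/s$. By Theorem~\ref{thm:profile} and $O(n)$ invariance, all moments of the rescaled field converge to those of the stated limit, which is determined by its moments. The bound \eqref{eq:subG} supplies uniform integrability for the exponential moments. For $d<8$, \eqref{eq:nuF} gives $\nu^\free_{c,N}=\nu_c-qv_N+o(w_N)$, which proves the last statement.
\end{proof}

\section{Non-perturbative bounds}\label{sec:barriers}

This section uses only Section~\ref{sec:flow}.

\subsection{The bound on the coupling constant}

\begin{proposition}\label{prop:barrier}
Let $I_0$ be a compact set of values of $\nu$. There is a $\kappa>0$ such that, with
\[
\Gamma(\sigma)=\kappa^2+\frac{\kappa^3}{10}\int_0^\sigma\rho(s)\,ds\asymp\lambda(\sigma),
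\]
the following holds. If $\nu\in I_0$ and $b(0,s)\le3$ for all $s\le\sigma$, then
\begin{equation}\label{eq:barrier}
w(z,\sigma)<\bar w(z,\sigma):=\frac1{\Gamma(\sigma)-\kappa z}\qquad(0\le z<\Gamma(\sigma)/\kappa).
\end{equation}
\end{proposition}

\begin{proof}
Choose $\kappa\le1/(2n+4)$ so small that, for all $\nu\in I_0$, the function $w(\cdot,0)$ is defined on $[0,\kappa]$ and is less than $\kappa^{-2}$ there. Then \eqref{eq:barrier} holds at $\sigma=0$. Since $\rho\le1$, we have $\Gamma/\kappa\le\kappa e^\sigma$, so $w$ is defined and continuous on the closed region $0\le z\le\Gamma(\sigma)/\kappa$.

If \eqref{eq:barrier} fails, there is a first time at which $(\Gamma-\kappa z)w=1$ for some $z$, and necessarily $z<\Gamma/\kappa$. At this point $w=\bar w$ and $\dot w\ge-\dot\Gamma\bar w^2$. If $z>0$, then $w'=\kappa\bar w^2$ and $w''\le2\kappa^2\bar w^3$. If $z=0$, then $w'\le\kappa\bar w^2$.

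Put $k=3+2\kappa z\bar w$. In both cases,
\[
zw'=\kappa z\bar w^2,\qquad3w+2zw'=k\bar w,\qquad5w'+2zw''\le2\kappa k\bar w^2,\qquad\kappa a-k=\kappa b-3 .
\]
We insert these in \eqref{eq:w} and divide by $\bar w^2$. The result is
\begin{equation}\label{eq:touch}
\kappa z\le\rho\Big(\frac{\kappa^3}{10}+E\Big),\qquad
E=\frac{2k(\kappa b-3)}{a^3}+(n-1)\frac{\kappa b-2}{b^3}.
\end{equation}

Suppose that $z\le\kappa/2$. Then $\bar w\le2\kappa^{-2}$, so $\kappa z\bar w\le1$. Since $w\le\bar w(z,\sigma)$ on $[0,z]$, we have
\[
\kappa b\le3\kappa+\kappa z\bar w\le\tfrac32,\qquad\kappa a\le\tfrac72 .
\]
Hence $E\le-9a^{-3}\le-\kappa^3/5$. The right-hand side of the inequality in \eqref{eq:touch} is then negative, a contradiction.

Suppose that $z>\kappa/2$. The first term of $E$ is positive only if $\kappa b>3$. In that case $k\le\kappa a$, and since $a\ge b$ the term is at most $2\kappa^2/b\le\kappa^3$. The second term is positive only if $\kappa b>2$, and then it is at most $(n-1)\kappa^3$. Thus \eqref{eq:touch} and $\rho\le1$ give $\kappa^2/2<(n+1)\kappa^3$, contrary to the choice of $\kappa$.
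\end{proof}

\subsection{The ordered phase: proof of Proposition~\ref{prop:ordered}}

In this subsection $t_N\le t\le\hat t\le1$, $\tau=t-t_*$ and $\hat\tau=\hat t-t_*$. Thus $\tau\ge(1-L^{-2})t$. The flow runs in the direction of decreasing $t$.

\begin{lemma}\label{lem:upper}
For $\eta\in(0,1)$ there is a $C_\eta$, independent of $\nu$ and $N$, such that if $\beta(Y,\hat t)\le(1-\eta)\hat\tau$, then
\[
\beta(y,t)\le(1-\tfrac12\eta)\tau\qquad(0\le y\le Y-C_\eta\hat t^{\,d/2-1}).
\]
\end{lemma}

\begin{proof}
Let $T=C_1t^{d/2}$ and $D=Y-C_2(\hat t^{\,d/2-1}-t^{d/2-1})-y$. On the region $D>0$, $y\ge0$, define
\[
\bar\beta=(1-\eta)\tau+T/D .
\]
Since $\beta'>0$, we have $\beta<\bar\beta$ at $t=\hat t$. Also, $\beta$ is bounded while $\bar\beta\to\infty$ as $D\downarrow0$. Consider a first point of contact. There $-\partial_t\beta\ge-\partial_t\bar\beta$.

At that point $\beta\ge T/D$ and $0<\beta'\le T/D^2$. If $y>0$, then also $\beta''\le\bar\beta''=2\beta'/D$. Using $(\beta+2y\beta')^2\ge8y\beta\beta'$, we obtain
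\[
\frac{\beta'}{\beta^2}\le\frac1T,\qquad\frac{2y\beta''}{(\beta+2y\beta')^2}\le\frac1{2D\beta}\le\frac1{2T}.
\]
By \eqref{eq:beta}, $-\partial_t\beta\le-1+(n+3)/C_1$. On the other hand,
\[
-\partial_t\bar\beta=-1+\eta-\frac{\partial_tT}D+\frac{T\partial_tD}{D^2}
\ge-1+\eta-\frac{(\partial_tT)^2}{4T\partial_tD}=-1+\eta-\frac{C_1d^2}{8C_2(d-2)}.
\]
For $C_1=3(n+3)/\eta$ and large $C_2$ this is a contradiction. Hence $\beta<\bar\beta$. If $C_\eta$ is large, then $T/D\le\frac12\eta\tau$ in the stated range of $y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ordered}]
By \eqref{eq:orderedhyp}, $\beta((1-2\eta)y_0,\hat t)\le(1-\eta\delta)\hat\tau$. Lemma~\ref{lem:upper} gives the first inequality, provided that $C_0\ge C_{\eta\delta}/\eta$.

For the second, fix a smooth nondecreasing function $F$ on $[0,3]$ such that $F(x)\le x-1$, with equality on $[0,2]$, and $F'(3)=0$. On $[0,3y_0]$ let
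\[
\underline\beta=\tau+\delta\hat\tau\big[F(y/y_0)-\eta(2-\tau/\hat\tau)\big].
\]
By \eqref{eq:orderedhyp}, $\beta>\underline\beta$ at $t=\hat t$. At a first point of contact we would have $-\partial_t\beta\le-\partial_t\underline\beta=-1-\eta\delta$.

Contact cannot occur at $y=3y_0$, since $\beta'>0=\underline\beta'$ there. At a contact with $y\le2y_0$ we have $y\beta''\ge0$, so \eqref{eq:beta} gives $-\partial_t\beta\ge-1$. At a contact with $2y_0<y<3y_0$ we have $\beta\ge\frac12\delta\hat\tau$ and $y\beta''\ge-C\delta\hat\tau/y_0$, so
\[
-\partial_t\beta\ge-1-\frac{C\hat t^{\,d/2}}{\delta\hat\tau y_0}\ge-1-\frac C{\delta C_0}.
\]
For large $C_0$, contact is therefore impossible. At $y=(1+3\eta)y_0$ we conclude that $\beta\ge\tau+\eta\delta\hat\tau\ge(1+\eta\delta)\tau$.
\end{proof}

\section{The RG flow: proof of Theorem~\ref{thm:flow}}\label{sec:RG}

\subsection{The critical point}

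Let $\mathcal D$ be the set of $\nu$ such that $\mu(\sigma,\nu)>0$ for some $\sigma$. It is open, and it is closed upwards since $Z>0$. It contains all large $\nu$, by \eqref{eq:single} for the $|\varphi|^4$ model and by $\chi_1(0)=1/(n\nu)$ for the $O(n)$ model.

As $\nu\to-\infty$, or $\nu\downarrow0$ for the $O(n)$ model, the length of a single spin diverges in probability. So does its magnetisation $M$ at $|h|=1$. Since $\beta(M^2,1)=1/M$, Lemma~\ref{lem:upper} applies with $\hat t=1$, $t_*=0$, $\eta=\frac12$ and any $N$. For large $M$ it gives $\beta(0,t)\le\frac34t$ for all $t$, so $\nu\notin\mathcal D$. Hence $\mathcal D=(\nu_c,\infty)$ for some $\nu_c$ in the parameter range.

Fix a compact neighbourhood $I_0$ of $\nu_c$. By \eqref{eq:mu}, $\mu$ increases whenever it is positive. Thus $\mu(\sigma)\le2$ implies $\mu\le2$ at all earlier times. For $\nu\in I_0$ and $\mu\le2$, Proposition~\ref{prop:barrier} gives $G\le C/\lambda$, and hence
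\begin{equation}\label{eq:muineq}
0\le\dot\mu-\mu\le C_1\alpha(1+\mu)^{-2}.
\end{equation}
Since $\alpha$ decreases, for $\vartheta\in(0,1)$ we have the implication
\begin{equation}\label{eq:trap}
\mu(\sigma)<-\vartheta\ \text{ and }\ C_1\alpha(\sigma)<\vartheta(1-\vartheta)^2
\quad\Longrightarrow\quad\mu(s)<-\vartheta\ \text{ for all }s\ge\sigma .
\end{equation}
The hypothesis of \eqref{eq:trap} is open in $\nu$, and its conclusion implies $\nu\notin\mathcal D$. The hypothesis must therefore fail at $\nu_c$. With $\vartheta=8C_1\alpha(\sigma)$, this gives $-8C_1\alpha\le\mu(\sigma,\nu_c)\le0$ for large $\sigma$.

Choose $K>2/(1-L^{-2})$ with $K^{-1}<\inf_\sigma(1+\mu(\sigma,\nu_c))$. Choose $\sigma_0$ such that the second hypothesis of \eqref{eq:trap} holds at $\sigma_0$ for $\vartheta=1-K^{-1}$. Finally, choose $I\subset I_0$ so that $1+\mu>K^{-1}$ on $[0,\sigma_0]\times I$. A trajectory which leaves $\A$ can then never return. This proves (i) and the first statement of (ii).

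On $\A$ we have $a\ge b\ge K^{-1}$, and $|X_1|=w/(ab^3)$ by \eqref{eq:dict}. For $z\le\Gamma/(2\kappa)$, \eqref{eq:barrier} gives $|X_1|\le2K^4/\Gamma$. For larger $z$, the inequality $a\ge2zw$ gives $|X_1|\le K^3/(2z)\le K^3\kappa/\Gamma$. Therefore
\begin{equation}\label{eq:X1}
\sup_\zeta|X_1|\le C\lambda^{-1}\qquad\text{on }\A .
\end{equation}

\subsection{Derivatives of the flow}

Let $\|F\|_k=\sup_\zeta(1+\zeta)^{-k}|F(\zeta)|$. We write $F=\cO(\lambda^p)$ if $\|F(\cdot,\sigma)\|_k\le C\lambda(\sigma)^p$ for some $k$ and $C$. Unless a particular trajectory is specified, such bounds are uniform on $\A$.

Let $(\sigma,\nu)\in\A$. Backward integration of \eqref{eq:muineq} gives $|\mu(s)|\le2e^{-(\sigma-s)}+C\alpha(s)$ for $s\le\sigma$. Hence
\begin{equation}\label{eq:intmu}
\int_s^{s'}|x_0-1|\le C+C\log\frac{\lambda(s')}{\lambda(s)}\qquad(s\le s'\le\sigma).
\end{equation}
In particular, $\exp\int_s^{s'}(2x_0-3)\le Ce^{-(s'-s)/2}$. Since $X\le x_0$, the diffusion in \eqref{eq:FK} obeys
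\[
-\frac d{ds}\E\zeta_s^k\le k(2k-2+m)\rho\,\E\zeta_s^{k-1}+k(2x_0-3)\E\zeta_s^k .
\]
By induction on $k$, and by \eqref{eq:rho},
\begin{equation}\label{eq:moments}
\E(1+\zeta_s)^k\le C_k(1+\zeta)^k,\qquad\text{and}\qquad\E\zeta_s\le C\rho(s)\ \text{ if }\zeta=0 .
\end{equation}

Since $H\le2x_0$, each row of \eqref{eq:table} has $U\le8|x_0-1|-\iota$, where $\iota=0$ for $X_1$ and $f$, and $\iota=1$ otherwise. By \eqref{eq:FK}, \eqref{eq:intmu} and \eqref{eq:moments}, for $\sigma'\le\sigma$,
\begin{equation}\label{eq:Duhamel}
\|F(\sigma)\|_k\le C_k\,\mathcal K(\sigma',\sigma)\|F(\sigma')\|_k+C_k\int_{\sigma'}^\sigma\mathcal K(s,\sigma)\|S(s)\|_k\,ds,
\end{equation}
where $\mathcal K(s,\sigma)=e^{-\iota(\sigma-s)}(\lambda(\sigma)/\lambda(s))^C$. The initial data are controlled by Lemma~\ref{lem:reg}. When $\iota=1$, it follows that $S=\cO(\lambda^p)$ implies $F=\cO(\lambda^p)$, for any real $p$.

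We apply this to the rows of \eqref{eq:table} in turn, starting from \eqref{eq:X1} and taking $k=0$ for $X_2$. This gives
\begin{equation}\label{eq:tree}
\sup_\zeta|X_2|\le C\lambda^{-2},\qquad X_3=\cO(\lambda^{-3}),
\end{equation}
which completes the proof of (ii). Now $H'=4X_1+2\zeta X_2=\cO(\lambda^{-1})$ and $H''=6X_2+2\zeta X_3=\cO(\lambda^{-2})$. Thus, along any trajectory in $\A$ and with uniform constants,
\begin{equation}\label{eq:fstep}
f=\cO(\lambda^p)\quad\Longrightarrow\quad f_1=\cO(\lambda^{p-1}),\quad f_2=\cO(\lambda^{p-2}).
\end{equation}
Since \eqref{eq:Duhamel} gives $f=\cO(\lambda^C)$, we also obtain the crude bounds
\begin{equation}\label{eq:crude}
f,\ f_1,\ f_2,\ \tilde f,\ \tilde f_1=\cO(\lambda^C).
\end{equation}

We need lower bounds as well. Let $F$ be $-X_1$ or $f$, and start the diffusion at $\zeta=0$. By Markov's inequality, with probability at least $\frac12$ both $\zeta_0\le C$ and $\int_0^\sigma|U|\le4\int_0^\sigma\E|U|$. Since $F(\cdot,0)$ is positive and continuous, \eqref{eq:FK} gives
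\begin{equation}\label{eq:lowerFK}
F(0,\sigma)\ge c\exp\Big(-4\int_0^\sigma\E|U(\zeta_s,s)|\,ds\Big),\qquad
|U|\le4|x_0-1|+6\zeta\sup_{[0,\zeta]}|X_1| .
\end{equation}
By \eqref{eq:X1}, \eqref{eq:intmu} and \eqref{eq:moments}, the integral is at most $C+C\log\lambda$. Therefore, on $\A$,
\begin{equation}\label{eq:lower}
G\ge c\lambda^{-C},\qquad Z\ge c\lambda^{-C},\qquad|\nu-\nu_c|\le C\lambda^Ce^{-\sigma}.
\end{equation}
The last bound follows from the second, because $|u|\le2t$ on $\A$ and the sections of $\A$ are intervals.

\subsection{Proof of Theorem~\ref{thm:flow}(iii) for $d=4$}

\subsubsection{The critical coupling constant}

Let $\nu=\nu_c$. Then $x_0=1+O(\lambda^{-1})$ and $x_k=O(\lambda^{-k})$ for $k=1,2,3$. At $\zeta=0$, \eqref{eq:linear} gives
\[
\dot x_1=O(\lambda^{-2}),\qquad\dot x_2=-x_2+6x_1^2+O(\lambda^{-3}).
\]
Thus $y=x_2-6x_1^2$ obeys $\dot y=-y+O(\lambda^{-3})$, and so $y=O(\lambda^{-3})$. By \eqref{eq:GZ},
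\begin{equation}\label{eq:betafn}
\dot G=-2(n+8)\rho G^2+O(\lambda^{-3}).
\end{equation}

We claim that $G\ge c/\lambda$. Suppose first that $G\le\lambda^{-3/2}$ for all large $\sigma$. Backward integration of \eqref{eq:mu} from infinity gives $\mu=O(\lambda^{-3/2})$, and \eqref{eq:tree} gives $X_1=\cO(\lambda^{-3/2})$. The integral in \eqref{eq:lowerFK} is then bounded, so $G\ge c$, a contradiction.

Hence $1/G<\lambda^{3/2}$ at arbitrarily large times. While $1/G\le\lambda^{3/2}$, \eqref{eq:betafn} shows that $\partial_\sigma(1/G)\le C$. For large $\sigma$ this is less than $\partial_\sigma\lambda^{3/2}$, so the inequality persists. Therefore $1/G\le C\lambda$, as claimed.

It follows that $\partial_\sigma(1/G)=2(n+8)\rho+O(\lambda^{-1})$. Let $R(\sigma)=\int_0^\sigma\rho$. Each scale has length $\log L^2$ in $\sigma$, and contributes
\[
L^{-4j}\int_{L^{-2j}}^{L^{-2(j-1)}}t^{-3}dt=\tfrac12(1-L^{-4})
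\]
to $R$. Consequently,
\begin{equation}\label{eq:Gcrit}
\frac1G=2(n+8)R+O(\log\sigma)=\frac{B\sigma}{\log L^2}+O(\log\sigma).
\end{equation}

\subsubsection{The critical mass derivative}

We remain at $\nu_c$. Let $\Pi(\sigma)=\exp\int_0^\sigma2(n+2)\rho G$. By \eqref{eq:Gcrit}, the integrand is $\hat\gamma\dot R/R+O(\sigma^{-2}\log\sigma)$. Hence $\Pi$ is a positive multiple of $\sigma^{\hat\gamma}(1+O(\omega))$.

Suppose that $f=\cO(\lambda^p)$. By \eqref{eq:fstep} and \eqref{eq:linear},
\[
\dot f(0)=O(\lambda^{p-1}),\qquad\dot f_1(0)=-f_1(0)+4x_1f(0)+O(\lambda^{p-2}).
\]
As above, this implies $f_1(0)=4x_1f(0)+O(\lambda^{p-2})$. Then \eqref{eq:GZ} gives $\dot Z=-2(n+2)\rho GZ+O(\lambda^{p-2})$. We have shown that
\begin{equation}\label{eq:boot}
f=\cO(\lambda^p)\quad\Longrightarrow\quad
\partial_\sigma(\Pi Z)=O(\lambda^{p+\hat\gamma-2}),\qquad f=x_0^2Z+\cO(\lambda^{p-1}).
\end{equation}

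If $p+\hat\gamma>1$, integration gives $Z=O(\lambda^{p-1})$, so $p$ can be replaced by $p-1$. By \eqref{eq:crude} we may start with a large $p\in\frac12-\hat\gamma+\N$, and we reach $p=\frac12-\hat\gamma$ after finitely many steps. Then $\Pi Z$ is bounded, and \eqref{eq:boot} gives
\begin{equation}\label{eq:fcrit}
f=\cO(\lambda^{-\hat\gamma}).
\end{equation}
One more application shows that $\Pi Z$ converges, with error $O(\lambda^{-1})$.

If the limit were zero, we could integrate \eqref{eq:boot} from infinity and replace $p$ by $p-1$ for every $p\le-\hat\gamma$. Then $Z$ would decay faster than every power of $\lambda$, contrary to \eqref{eq:lower}. The limit is therefore positive, and $Z=A^{-1}\sigma^{-\hat\gamma}(1+O(\omega))$ for some $A>0$. With \eqref{eq:Gcrit}, this proves (iii) at $\nu_c$.

\subsubsection{Near-critical trajectories}

Let $(\sigma,\nu)\in\A$ with $\sigma$ large, and let $\sigma'=\sigma-C_2\log\sigma$. At time $s$,
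\[
\partial_\nu X=-e^sf,\qquad\partial_\nu X_1=-e^sf_1,\qquad\partial_\nu f=e^s\tilde f .
\]
By \eqref{eq:crude} and the last bound in \eqref{eq:lower}, we can fix $C_2$ so that, for $s\le\sigma'$, the functions $X,X_1,f$ differ from their values at $\nu_c$ by $\cO(\sigma^{-2})$. Thus (iii) holds at $(\sigma',\nu)$, and \eqref{eq:fcrit} holds along this trajectory up to time $\sigma'$.

Since $\lambda(\sigma)\asymp\lambda(\sigma')$, \eqref{eq:Duhamel} extends \eqref{eq:fcrit} up to time $\sigma$. By \eqref{eq:GZ}, \eqref{eq:X1}, \eqref{eq:tree} and \eqref{eq:fstep}, we have $\dot G=O(\sigma^{-2})$ and $\dot Z=O(\sigma^{-1-\hat\gamma})$ on $[\sigma',\sigma]$. The relative changes in $G$, $Z$, $\bar G$ and $\bar Z$ over this interval are therefore $O(\sigma^{-1}\log\sigma)$. This proves (iii) for $d=4$. \qed

\subsection{Proof of Theorem~\ref{thm:flow}(iii) for $d>4$}

Now $\lambda=1$. By \eqref{eq:GZ}, \eqref{eq:X1}, \eqref{eq:tree} and \eqref{eq:crude}, both $\dot G$ and $\dot Z$ are $O(\alpha)$ on $\A$. At $\nu_c$, $G$ and $Z$ therefore converge with error $O(\alpha)$. The limits are positive by \eqref{eq:lower}, and we call them $g_\infty$ and $A^{-1}$.

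We have $\partial_\nu x_k=-e^\sigma f_k(0)$ and $\partial_\nu f_k(0)=e^\sigma\tilde f_k(0)$. By \eqref{eq:crude}, the $\nu$-derivatives of the right-hand sides of \eqref{eq:GZ} are $O(\alpha e^\sigma)$. Hence
\[
|\partial_\nu G|+|\partial_\nu Z|\le C+C\int_0^\sigma\alpha(s)e^s\,ds\le C(1+\sigma)(1+\alpha e^\sigma).
\]
Since $|\nu-\nu_c|\le Ce^{-\sigma}$ by \eqref{eq:lower}, $G$ and $Z$ differ from their critical values by $O(\omega)$. This completes the proof of Theorem~\ref{thm:flow}. \qed

\end{document}
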